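\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bh}{\mathbf h}
\newcommand{\eps}{\varepsilon}
\newcommand{\base}{\operatorname{base}}

\begin{document}
\title{Large deviations of multi--species ASEP and $q$--TAZRP\\ from arbitrary initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exponential asymptotics of the probability distributions of the multi--species ASEP and $q$--TAZRP, for any number of species and any macroscopic initial profile. Each projection onto the first $k$ species has an entropy production, and the rate function is the mass of the smallest positive measure which dominates all of them. For ASEP we prove a full large deviation principle, also when all particles have distinct species. For $q$--TAZRP we prove matching bounds at every trajectory of bounded density.

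We also find the tails of a single second class particle in ASEP. Here the rate contains an additional term proportional to $\log(1/q)$, which causes a phase transition.
\end{abstract}

\section{Introduction}
The multi--species versions \cite{L,T} of ASEP \cite{Sp} and $q$--TAZRP \cite{SW} are integrable, and there are exact formulas for their distributions; see for example \cite{TW2,TW3,BW}. Kuan \cite{K} showed that for $q$--exchangeable initial conditions, the distribution is the single--species one times an explicit factor. For other initial conditions the species interact in an essential way. The typical behavior of multi--species ASEP is nevertheless well understood \cite{ACG,ACH,BD}. The next question is how small the probability of any other behavior is.

For one species, the density follows the entropy solution of a conservation law \cite{Re}. Jensen \cite{J} and Varadhan \cite{V} proposed that any other weak solution has probability about $e^{-NI}$, where $I$ is the positive part of its entropy production. For TASEP they proved the upper bound, and the lower bound for special solutions. Quastel and Tsai \cite{QT} used determinantal formulas to prove a full large deviation principle for TASEP, whose rate function is the liminf of $I$ along a class of elementary solutions. For ASEP with step initial condition, the one--point rate function was found in \cite{DZ}. Related results are \cite{BBMN} for viscous conservation laws and \cite{DDV} for the directed landscape. We know of no earlier dynamical result of this kind for several species, even when $q=0$.

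In this paper we determine how the deviations of different species combine. Let $\mu_k$ be the entropy production of the projection onto the first $k$ species. The joint rate function is the mass of $\mu_1^+\vee\dots\vee\mu_n^+$ (Theorems \ref{main} and \ref{full}). In particular, apart from the ordering of their densities, the projections impose no constraint on each other. For ASEP this rate depends on $q$ only through a change of time. That is no longer true for a species consisting of one particle, whose tails we compute in Theorem \ref{second}. For $q$--TAZRP we treat homogeneous rates, and we do not treat trajectories in which the density is unbounded.

The proof uses monotonicity and time reversal. The main step is that the cheapest noise which holds an antishock in one projection is invisible to all densities outside the range of that antishock. The ordering forces every other projection either to have such a density or to share the antishock. General trajectories are assembled from this case by a blow--up argument. No single--species large deviation principle is assumed. For the second class particle we also use a duality.

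Section \ref{s2} contains deterministic lemmas about weak solutions. Section \ref{s3} proves the results for height functions, and section \ref{s4} treats the second class particle.

\section{Background and preliminary lemmas}\label{s2}
\subsection{Weak solutions}
Fix $\bar\rho<\infty$, a flux $f\in C^2[0,\bar\rho]$ with $f''<0$, and $V\ge\max|f'|$. Let $S$ be continuous on $[0,\bar\rho]$ and $C^2$ in the interior, with $\inf S''>0$. Let $G'=S'f'$. A \emph{weak solution} is a Lipschitz function $h(x,t)$ whose \emph{density} $\rho=-h_x$ lies in $[0,\bar\rho]$ and which satisfies $h_t=f(\rho)$ almost everywhere. Its entropy production is the distribution
$$\mu=\partial_tS(\rho)+\partial_xG(\rho).$$
Adding an affine function to $S$ does not change $\mu$. The reflection $h(x,t)\mapsto-h(-x,-t)$ preserves weak solutions, and it reflects $\mu$ and changes its sign.

Set $f^*(v)=\max_{0\le k\le\bar\rho}(f(k)-vk)$ and $\Phi(x,t)=tf^*(x/t)$. The function $f^*$ is $C^1$, and strictly convex on $[f'(\bar\rho),f'(0)]$. For $t>0$, $\Phi$ is a $C^1$ solution with gradient $(-k,f(k))$ on the ray $x=f'(k)t$. Since $h_t+vh_x\le f^*(v)$, weak solutions and their uniform limits satisfy
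\begin{equation}\label{cone}
h(z')-h(z)\le\Phi(z'-z)
\end{equation}
whenever $z'$ is later than $z$ and the segment between them lies in the domain.

The \emph{Hopf--Lax solution} with initial value $g$ is $\min_y\{g(y)+\Phi(x-y,t)\}$. The minimum is attained with $(x-y)/t\in[f'(\bar\rho),f'(0)]$. This is the viscosity solution, and its density is the entropy solution, so $\mu\le0$; see \cite{CL,Da}.

The \emph{planes} are $\ell_\rho(x,t)=f(\rho)t-\rho x$. A \emph{two--plane solution} is a continuous function which is a plane plus a constant on each side of a line. Let $v$ be the speed of the line and $F(k)=f(k)-vk$. The left and right densities then satisfy $F(\rho^-)=F(\rho^+)=:j$. If $\rho^-\le\rho^+$, we have a Hopf--Lax solution. If $\rho^-=\beta>\alpha=\rho^+$, we have an \emph{antishock}, and $\mu$ is the measure $K\,dt$ on the line, where
\begin{equation}\label{K}
K=G(\alpha)-G(\beta)-v(S(\alpha)-S(\beta))=\int_0^{\bar\rho}(f(k)-vk-j)^+S''(k)\,dk=:K(v,j).
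\end{equation}
For a two--plane solution $w$, let $K(w)$ be this number if $w$ is an antishock, and $0$ otherwise.

\subsection{Solutions with small entropy production}
The first lemma adapts an argument of De Lellis, Otto and Westdickenberg \cite{DOW}.

\begin{lemma}\label{stab}
(a) Let weak solutions $h^m$ converge locally uniformly to $w$ in an open set $U$, and suppose that $(\mu^m)^+\to0$ on compact sets. Then in every closed triangle in $U$ with apex $(x,t)$ and base $[x-V\tau,x+V\tau]\times\{t-\tau\}$, $w$ is the Hopf--Lax solution determined by its values on the base.

(b) There is a bounded increasing concave function $\chi$ with $\chi(0+)=0$ and the following property. If $h$ is a weak solution in $D=[-3Vr,4Vr]\times[0,r]$, then on $[0,Vr]\times[0,r]$ it is within $r\chi(\mu^+(D^\circ)/r)$ of the Hopf--Lax solution started from $h(\cdot,0)$.
\end{lemma}
\begin{proof}
(a) One inequality is \eqref{cone}. By the local comparison principle \cite{CL}, the other follows if $w$ is a viscosity supersolution. Suppose that $\zeta$ is $C^1$ and $w-\zeta$ has a strict local minimum $0$ at $z_0$. In a small ball around $z_0$, set $\varphi=(\zeta+\delta-h^m)^+$. For small $\delta$ and large $m$, this function has compact support and is at most $2\delta$. The set $A=\{\varphi>0\}$ contains a ball of radius $c\delta$, and it shrinks to $z_0$ as $m\to\infty$ and then $\delta\to0$.

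Write $\rho=\rho^m$, and take averages and covariances over $A$. Since $\int\nabla\varphi=0$, we have $\langle\zeta_t\rangle=\langle f(\rho)\rangle$ and $\langle\zeta_x\rangle=-\langle\rho\rangle$. Testing $\mu^m$ against $\varphi$ gives
$$\operatorname{Cov}(S(\rho),f(\rho))-\operatorname{Cov}(G(\rho),\rho)\le 2\delta\,(\mu^m)^+(A)/|A|+C\operatorname{osc}_A\nabla\zeta .$$
The left side is half the average, over two independent values $a,b$ of $\rho$, of
$$-\frac12\int_a^b\!\!\int_a^b(S'(k)-S'(l))(f'(k)-f'(l))\,dk\,dl\ \ge\ c|a-b|^4 .$$
So the variance of $\rho$ tends to $0$, and $\zeta_t(z_0)=f(-\zeta_x(z_0))$.

(b) Scale to $r=1$, and apply (a) and the Arzel\`a--Ascoli theorem. Take $\chi$ to be the concave majorant of the resulting modulus.
\end{proof}

\begin{lemma}\label{liou}
Let $h^m$ be weak solutions on balls exhausting $\R^2$, converging locally uniformly to $w$. Suppose that $|\mu^m|\to0$ on compact sets disjoint from the line $x=vt$, and that $w(vt,t)=jt$. Then $w$ is a two--plane solution for this line, and $\mu^m$ converges as a distribution to the entropy production of $w$.
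\end{lemma}
\begin{proof}
Call a segment with speed in $[f'(\bar\rho),f'(0)]$ \emph{tight} if $w$ gives equality in \eqref{cone} along it. Apply Lemma \ref{stab}(a) to $h^m$ and to its reflection. Each point $z$ off the line is then the end of a tight segment and the start of another, both of length comparable to the distance from $z$ to the line. By \eqref{cone} and strict convexity of $f^*$, consecutive tight segments have the same speed $f'(k)$. So $z$ is interior to a tight segment, which can be prolonged in each direction forever or until it meets the line.

Near $z$, \eqref{cone} bounds $w$ above and below by $C^1$ functions which agree at $z$. Hence $w$ is differentiable at $z$, with gradient $(-k,f(k))$. If $f'(k)\ne v$, the segment meets the line. Varying the meeting point in \eqref{cone} then gives $f(k)-vk=j$. Thus $k$ takes at most three values. By Darboux's theorem it is constant on each horizontal half--line, and by continuity of $w$ it is constant on each half--plane.

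Now $\rho^m\rightharpoonup\rho$ and $f(\rho^m)=h^m_t\rightharpoonup w_t=f(\rho)$. Since $f(\rho)+f'(\rho)(\rho^m-\rho)-f(\rho^m)\ge c|\rho^m-\rho|^2$, the convergence is strong. This gives the last claim.
\end{proof}

\subsection{Ordered families}
\begin{definition}
Let $\bh=(h_1,\dots,h_n)$ be weak solutions on $\R\times[0,T]$ with $\rho_1\le\dots\le\rho_n$. Set
$$I(\bh)=\sup\Big\{\sum_k\mu_k(\varphi_k):\ \varphi_k\in C_c^\infty(\R\times(0,T)),\ \varphi_k\ge0,\ \sum_k\varphi_k\le1\Big\}.$$
For any other $\bh$, set $I(\bh)=\infty$.
\end{definition}
If $I(\bh)<\infty$, each $\mu_k$ is a Radon measure, and $I(\bh)$ is the mass of the least upper bound
$$\nu=\mu_1^+\vee\dots\vee\mu_n^+ .$$
Since $S$ and $G$ are bounded, testing against products of cutoff functions shows that $|\mu_k|$ is then finite on every set $[-M,M]\times(0,T)$.

\begin{lemma}\label{order}
Let $w_1,\dots,w_n$ be two--plane solutions for the same line, with ordered densities. Suppose that $w_k$ is an antishock with densities $\beta>\alpha$. Then up to a constant, each $w_l$ is either $w_k$ or a plane $\ell_\rho$ with $\rho\notin(\alpha,\beta)$.
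\end{lemma}
\begin{proof}
Let $l>k$. Then $\rho_l^-\ge\beta$ and $\rho_l^+\ge\alpha$, so $F(\rho_l^+)=F(\rho_l^-)\le j$. If $\rho_l^+<\beta$, this forces $\rho_l^+=\alpha$ and $\rho^-_l=\beta$. Otherwise both densities lie where $F$ is strictly decreasing, so they are equal. The case $l<k$ is symmetric.
\end{proof}

The next proposition is a blow--up argument of the kind used for traces in \cite{Va}. Let $\Gamma$ be a finite union of Lipschitz graphs $x=\gamma_i(t)$, and let $\delta>0$. Write $D_z=z+[-10Vr,10Vr]\times[0,r]$. Call a time $t$ \emph{$r$--good} if two conditions hold. First, the rectangles $D_z$ are disjoint for distinct points $z$ of $\Gamma$ at time $t$. Second, for each such $z$ there are two--plane solutions $w_1,\dots,w_n$, with ordered densities and a common line through $z$, such that
\begin{equation}\label{good}
|h_k-w_k|\le\delta r\ \text{ on }D_z,\qquad rK(w_k)\le\nu(D_z^\circ)+\delta r .
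\end{equation}

\begin{proposition}\label{blow}
If $I(\bh)<\infty$, the measure of the set of $t\in(0,T)$ which are not $r$--good tends to $0$ as $r\to0$.
\end{proposition}
\begin{proof}
Almost every $t$ has the following properties. All the functions $\gamma_i$ and $h_k(\gamma_i(\cdot),\cdot)$ are differentiable at $t$. Graphs which meet at time $t$ have the same derivative there. Finally, $|\mu_k|(B_r(z)\setminus\Gamma)=o(r)$ for $z=(\gamma_i(t),t)$, because a Radon measure which vanishes on $\Gamma$ has one--dimensional density zero at almost every point of $\Gamma$ \cite[Theorem 2.56]{AFP}.

For such $t$, Lemma \ref{liou} applies to every subsequential limit of $(\bh(z+r\,\cdot)-\bh(z))/r$. The limits have ordered densities, and $\mu^+$ of an open set is lower semicontinuous under convergence of distributions. Hence $t$ is $r$--good for all small $r$.
\end{proof}

\section{Multi--species $q$--TAZRP and ASEP}\label{s3}
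\subsection{Dynamics and Markov projections}
Fix $0\le q<1$ and let $[m]_q=(1-q^m)/(1-q)$. A height function of a configuration $\eta$ is a map $H:\Z\to\Z$ with $H(y-1)-H(y)=\eta(y)$. A jump from $y$ to $y+1$ raises $H(y)$ by one, and the reverse jump lowers it by one. All configurations are driven by the same independent Poisson clocks.

In ASEP, $y$ carries a clock of rate $1$ for the jump $y\to y+1$ and a clock of rate $q$ for the jump $y+1\to y$. Jumps onto occupied sites are suppressed. In $q$--TAZRP, $y$ carries a clock of rate $1/(1-q)$ with marks uniform in $[0,1/(1-q)]$. A particle jumps from $y$ to $y+1$ if the mark is less than $[\eta(y)]_q$. Let $\kappa$ be the total clock rate at $y$, and set $V=6\kappa$.

The update of $H(y)$ depends only on $H(y-1),H(y),H(y+1)$. It commutes with adding integers to $H$, and it preserves both orders $H\le H'$ and $\eta\le\eta'$. The $n$--species process is the evolution of $\eta_1\le\dots\le\eta_n$, where $\eta_k$ counts the particles of species at most $k$. For example, species $k$ leaves $y$ in $q$--TAZRP at rate $[\eta_k(y)]_q-[\eta_{k-1}(y)]_q$, as in \cite{K}.

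\subsection{Initial conditions}
Let $h_k^N(x,t)=N^{-1}H_k(\lfloor Nx\rfloor,Nt)$. We take any deterministic initial conditions for which $\bh^N(\cdot,0)$ converges locally uniformly to a Lipschitz function $\bh^0$. Call $\bh$ \emph{admissible} if it is continuous on $\R\times[0,T]$, starts from $\bh^0$, and has $0\le\rho_1\le\dots\le\rho_n\le\bar\rho$. Here $\bar\rho=1$ for ASEP, and $\bar\rho$ is any finite number for $q$--TAZRP. Let $\|\cdot\|_M$ be the supremum norm on $[-M,M]\times[0,T]$.

\subsection{Previous results from the single--species models}
Both models have stationary product measures of every density. For ASEP they are Bernoulli, and the mean current is $f(\rho)=(1-q)\rho(1-\rho)$. For $q$--TAZRP the marginals are proportional to $a^m/(q;q)_m$, and
$$f(\rho)=\frac a{1-q},\qquad\rho=\sum_{i\ge0}\frac{aq^i}{1-aq^i}.$$
Since $\rho$ is an increasing and strictly convex function of $a$, we have $f'>0$ and $f''<0$. In both models, reversing time in a stationary process reverses the direction of the jumps. So the stationary height process is invariant in law under reflection, up to an additive constant.

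Fix $\rho_0\in(0,\bar\rho)$. Let $S$ be the Cram\'er rate function of the marginal of density $\rho_0$, and normalize $G(\rho_0)=0$. For ASEP, $S''(\rho)=1/(\rho(1-\rho))$. Let $g$ be Lipschitz with density $\rho_0$ outside $[-M,M]$, and put $\mathcal S(g)=\int S(-g')$. Under the stationary measure of density $\rho_0$,
\begin{equation}\label{cramer}
N^{-1}\log\PP\big(h^N\text{ is within $\delta$ of $g+$const on }[-M,M]\big)\to-\mathcal S(g)
\end{equation}
as $N\to\infty$ and then $\delta\to0$. Since heights are monotone, this is Cram\'er's theorem for the increments over a fine partition. The upper bound does not require closeness inside an interval where $g$ is affine.

\subsection{Statement of main theorems}
\begin{theorem}\label{main}
For the $n$--species ASEP or $q$--TAZRP and every admissible $\bh$,
$$\inf_{M,\delta}\liminf_{N\to\infty}\frac1N\log\PP(\|\bh^N-\bh\|_M<\delta)=\inf_{M,\delta}\limsup_{N\to\infty}\frac1N\log\PP(\|\bh^N-\bh\|_M<\delta)=-I(\bh).$$
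\end{theorem}

In the next statement, heights are interpolated continuously between integer points and the topology is locally uniform convergence. We set $I=\infty$ on trajectories with the wrong initial value.

\begin{theorem}\label{full}
(a) The $n$--species ASEP satisfies the large deviation principle with speed $N$ and good rate function $I$.

(b) Start ASEP with a particle of species $y$ at each $y\in\Z$. Let $Nh^N(c;x,t)$ be the number of particles of species at most $Nc$ to the right of $Nx$ at time $Nt$. Then $h^N$ satisfies the large deviation principle with speed $N$ and good rate function
$$\sup_{n}\ \sup_{c_1<\dots<c_n}I\big(h(c_1;\cdot),\dots,h(c_n;\cdot)\big).$$
\end{theorem}

\begin{remark}
The rate is neither the sum nor the maximum of the rates of the projections. Let $h_1$ be an antishock. If $h_2$ is the same antishock, then $I=TK(h_1)$. If $h_2$ is a different antishock with $\rho_2\ge\rho_1$, then the two lines differ by Lemma \ref{order}, and $I=TK(h_1)+TK(h_2)$.
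\end{remark}

\subsection{Proof of main theorems}
\subsubsection{Generalities}
Let $D=[a,b]\times[s,t]$ be a rectangle, with $\base D=[a,b]\times\{s\}$. A \emph{path in $D$} is a rescaled trajectory of height functions which follows the clocks at the sites $\lfloor Na\rfloor<y<\lfloor Nb\rfloor$ and is arbitrary at the two end sites. Each argument below takes place in a bounded region.

\begin{lemma}\label{reg}
There are events $\Omega_N$ with $\PP(\Omega_N^c)\le Ce^{-cN^{3/2}}$, and numbers $\eps_N\to0$, with the following property. On $\Omega_N$, for all rectangles $D$ in the region, all paths $u,u'$ in $D$, and all $(x,\tau)\in D$ with $\min(x-a,b-x)\ge V(\tau-s)+\eps_N$,
\begin{gather}
(u-u')(x,\tau)\le\sup_{\base D}(u-u')+\eps_N,\label{comp}\\
u(x+\eps_N,s)-2\kappa(\tau-s)-\eps_N\le u(x,\tau)\le u(x-\eps_N,s)+2\kappa(\tau-s)+\eps_N.\label{lip}
\end{gather}
\end{lemma}
\begin{proof}
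Put $L=\lceil N^{3/4}\rceil$ and $\eps_N=CL/N$. Work with unscaled heights, shifted so that $H-H'$ has maximum $0$ on the base. For $m\ge1$, let $T_m(y)$ be the first time that $(H-H')(y)\ge m$. At an interior site this is a ring, and the rings for different $m$ are distinct. By monotonicity, one of $T_m(y\pm1)$ is strictly earlier.

Follow decreasing times from $y$ to the boundary. If \eqref{comp} fails at $y$, we find $L$ disjoint chains of rings. For some $d\ge L$, each chain visits $d$ consecutive sites in increasing time order and ends at $y$. All the chains lie in one time interval of length $d/V$ which starts at an integer. The expected number of such chains is at most $2(\kappa d/V)^d/d!\le2^{1-d}$. By the Mecke formula, the expected number of $L$--tuples of disjoint chains is at most $2^{(1-d)L}$. Now sum over $y$, $d$ and the time interval.

For \eqref{lip}, require that each $L\times L$ square with integer corners has at most $2\kappa L^2$ rings. Then bound $H(y)$ by the averages of $H$ over the $L$ sites to its left and to its right.
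\end{proof}

Let $E_\delta(D,g)$ be the event that some path in $D$ stays within $\delta$ of $g$. These events are independent for rectangles with disjoint interiors, and they grow when $D$ shrinks. Adding a constant to $g$ changes $\delta$ by at most $1/N$.

\begin{lemma}\label{plane}
For every density $\rho$, every $D$ and every $\delta>0$, there is $c>0$ with $\PP(E_\delta(D,\ell_\rho)^c)\le e^{-cN}$ for large $N$.
\end{lemma}
\begin{proof}
Use the stationary process of density $\rho$. At a fixed time, its spatial increments concentrate exponentially by Cram\'er's theorem. The increment in time of $\int_0^1h^N\,dx$ has two parts. One is a martingale with jumps of size $N^{-2}$ and total jump rate $O(N^2)$. The other is the time integral of an average of $N$ bounded local currents, which are $1$--dependent with mean $f(\rho)$. It concentrates exponentially, by stationarity and Jensen's inequality for exponential moments. Apply this on a fine grid of times, and use \eqref{lip} in between.
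\end{proof}

A \emph{cell} of size $r$ is a rectangle $C=[iVr,(i+1)Vr]\times[t_0+jr,t_0+(j+1)r]$. Let $C^{(p)}$ be $C$ widened by $p$ cells on each side. A \emph{$p$--chain} is a sequence of cells in consecutive rows whose indices $i$ change by at most $p$ at each step. Suppose that a function $\phi$ satisfies
\begin{equation}\label{chain}
\sup_C\phi\le\sup_{\base C^{(p)}}\phi+e(C)
\end{equation}
for every cell. By induction on rows, $\sup_C\phi$ exceeds the relevant initial supremum by at most the largest sum of $e$ along a $p$--chain ending at $C$.

Let $\PP_N$ be laws for the clocks with $\PP_N(\Omega_N)\to1$. Say that $g$ is \emph{carried} in $D$ if $\PP_N(E_\delta(D,g))\to1$ for all $\delta>0$. If $D$ has height $r$, let $D^-$ be $D$ narrowed by $3Vr$ on each side. Call $\psi$ an \emph{upper barrier} in $D$ if for all $\delta>0$, with probability tending to $1$, every path $u$ in $D$ satisfies
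$$\sup_{D^-}(u-\psi)\le\sup_{\base D}(u-\psi)+\delta .$$
\emph{Lower barriers} are defined with $\psi-u$ in place of $u-\psi$. We say that $\psi$ is \emph{transported} in $D$ if the same holds for $|u-\psi|$. The next lemma is the usual argument for monotone schemes \cite{BS}.

\begin{lemma}\label{barrier}
(a) A continuous function $\psi$ is an upper barrier in $D$ if each point has a rectangular neighborhood in $D$ where one of the following holds:
\begin{itemize}
\item[(i)] all planes are carried, $\psi$ is $C^1$, $-\psi_x$ is a possible density, and $\psi_t\ge f(-\psi_x)$;
\item[(ii)] for some carried $g$, $\psi-g$ is a nondecreasing function of $t$ alone;
\item[(iii)] $\psi$ is affine and $\psi_t\ge2\kappa$.
\end{itemize}
Reversing the inequality in (i) and the monotonicity in (ii) gives lower barriers.

(b) If all planes are carried in $D$, then all Hopf--Lax solutions are transported in $D$. In particular, under $\PP$ they are carried in every rectangle.
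\end{lemma}
\begin{proof}
(a) Take cells of a small size $r'$, and $\phi=u-\psi$. If $g$ is carried in $C^{(2)}$, then \eqref{comp} gives \eqref{chain} with $p=2$ and
$$e(C)=\sup_C(g-\psi)+\sup_{\base C^{(2)}}(\psi-g)+o_N(1).$$
In case (i), take $g$ to be the plane with the density of $\psi$ at a point of $C$. Then $e(C)\le o(r')+o_N(1)$, uniformly in $C$. In case (ii) we get $e(C)=o_N(1)$, and by \eqref{lip} the same holds in case (iii). A chain has at most $r/r'$ cells. Let $N\to\infty$ and then $r'\to0$.

(b) Let $g$ be the initial value. The functions $g(y)+\Phi(x-y,t+\eps)$ are upper barriers which start above $g$. The minimum of finitely many of them approximates the solution. A mollification of the solution, slightly shifted in time, is a lower barrier by Jensen's inequality.
\end{proof}

\subsubsection{The upper bound}
Let $-\bar I$ be the middle expression in Theorem \ref{main}, and assume $\bar I<\infty$. Define
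$$J(D,g)=\lim_{\delta\to0}\liminf_{N\to\infty}-N^{-1}\log\PP(E_\delta(D,g)).$$
For rectangles $D_i$ with disjoint interiors and any choice of species $k_i$, independence gives
\begin{equation}\label{super}
\sum_iJ(D_i,h_{k_i})\le\bar I .
\end{equation}

By \eqref{lip}, each $h=h_k$ is Lipschitz. Suppose that it is not a weak solution. Then there are $c>0$, a density $\rho$ and a set $A$ of positive measure with the following property. For all $z\in A$ and all small $r$, put $D=z+[-2Vr,2Vr]\times[0,r]$ and normalize $h-\ell_\rho$ to vanish at $z$. Its absolute value is then at most $cr/10$ on $\base D$, and at least $cr/2$ at $z+(0,r)$. By \eqref{comp}, the events $\Omega_N$, $E_\delta(D,h)$ and $E_{cr/10}(D,\ell_\rho)$ are incompatible for small $\delta$. Lemma \ref{plane}, with $rN$ in place of $N$, gives $J(D,h)\ge c'r$. One can choose of order $r^{-2}$ disjoint such rectangles, which contradicts \eqref{super}. So each $h_k$ is a weak solution.

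For a weak solution $h$, put
$$\omega_r(a,s)=\Big|\frac{h(a,s+r)-h(a,s)}r-f(\rho(a,s))\Big|+\frac1r\int_{a-2Vr}^{a+2Vr}|\rho(x,s)-\rho(a,s)|\,dx .$$
This is bounded, and tends to $0$ almost everywhere as $r\to0$.

\begin{lemma}\label{slice}
There is a bounded function $\chi_1$ with $\chi_1(0)=\chi_1(0+)=0$ such that for small $r$ and $D=[a-2Vr,b+2Vr]\times[s,s+r]$,
\begin{multline*}
J(D,h)\ge\int_a^b\big[S(\rho(x,s+r))-S(\rho(x,s))\big]dx+r\big[G(\rho(b,s))-G(\rho(a,s))\big]\\
-r\chi_1\big(\omega_r(a,s)+\omega_r(b,s)\big).
\end{multline*}
\end{lemma}
\begin{proof}
Let $g_0=h(\cdot,s)$ on $\base D$. Continue it to the left with density $\rho(a,s)$ on a unit interval, then with a density moving linearly to $\rho_0$ on a second unit interval, and then with density $\rho_0$. Do the same on the right, using $\rho(b,s)$. For small $r$, the two continuations are initial values of $C^1$ solutions $w^-$ and $w^+$, which we take to be planes near $a$ and $b$ respectively.

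Fix a large $M$, and consider the stationary process of density $\rho_0$. Require that it is within $\delta$ of $g_0$ on $[-M,M]$ at time $s$. Require also $E_\delta(D,h)$, and the events $E_\delta$ for $w^\pm$ in the two rectangles between $D$ and $x=\pm M$. These four events are independent, and the last two have probability tending to $1$.

By \eqref{comp}, on $\Omega_N$ the height at time $s+r$ is then within $O(\delta)$ of $h$ on $[a,b]$, of $w^-$ on $[-M+1,a-4Vr]$, and of $w^+$ on $[b+4Vr,M-1]$. Let $g_1$ be obtained by linear interpolation in the two gaps. Stationarity and \eqref{cramer} give $J(D,h)\ge\mathcal S(g_1)-\mathcal S(g_0)$.

The density of $g_1$ in the left gap is $\rho(a,s)+O(\omega_r(a,s))$, and $w^-$ produces no entropy. Hence the contribution of $x<a$ to $\mathcal S(g_1)-\mathcal S(g_0)$ is at least $-rG(\rho(a,s))$, up to the stated error. In the same way, $x>b$ contributes at least $rG(\rho(b,s))$.
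\end{proof}

Fix $d>0$. Let $dr\,m_k(a,s)$ be the sum of the first two terms on the right in Lemma \ref{slice}, for $h=h_k$ and $b=a+d$. Tile the plane by translates of $D$. Apply \eqref{super} with the best species in each tile, and average over translations of the tiling. For compact $A\subset\R\times(0,T)$, dominated convergence gives
$$\limsup_{r\to0}\int_A\max_km_k^+\,da\,ds\le\bar I .$$
As $r\to0$ and then $d\to0$, $m_k$ converges to $\mu_k$ as a distribution. Since $\sum_k\varphi_km_k\le\max_km_k^+$, we conclude that $I(\bh)\le\bar I$.

\subsubsection{The lower bound in the simplest case}
The barriers below are inspired by the test functions for flux limiters in \cite{IM}.

\begin{proposition}\label{anti}
Let $w_1,\dots,w_p$ be antishocks in the strip $\R\times[0,r]$, with densities $\beta_i>\alpha_i$. Suppose that their jump segments lie in disjoint rectangles $D_i$ of height $r$, away from the vertical sides. Then there are events $B_N$, determined by the clocks of the strip, with
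$$\PP(B_N)\ge\exp\Big(-Nr\sum_iK(w_i)-o(N)\Big),$$
such that under $\PP(\,\cdot\,|B_N)$ the following hold for every rectangle $D$ in the strip.

(a) If $D$ meets no segment, every Hopf--Lax solution is transported in $D$.

(b) If $D$ meets no segment other than the $i$th, then $w_i$ and all planes $\ell_\rho$ with $\rho\notin(\alpha_i,\beta_i)$ are transported in $D$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Extend $w_i$ from $D_i$ to a weak solution $\tilde w$ on the strip which is $C^1$ off the segment and has density $\rho_0$ far away. This is possible if the density varies slowly enough. Then $\mathcal S(\tilde w(\cdot,r))-\mathcal S(\tilde w(\cdot,0))=rK(w_i)$.

The reflection of $\tilde w$ has a single jump, which is an entropic shock, so it is a Hopf--Lax solution. By \eqref{cramer} and Lemma \ref{barrier}(b), the stationary process follows it on a large window, up to a constant, with probability at least $\exp(-N\mathcal S(\tilde w(\cdot,r))-o(N))$. By reflection invariance the same bound holds for $\tilde w$. To follow $\tilde w$, the process must start near $\tilde w(\cdot,0)$, and independently $E_\delta(D_i,w_i)$ must occur. Using \eqref{cramer} again, we get $\PP(E_\delta(D_i,w_i))\ge\exp(-NrK(w_i)-o(N))$ for every $\delta$. Take $B_N=\bigcap_iE_{\delta_N}(D_i,w_i)$, where $\delta_N\to0$ slowly enough.

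\emph{Step 2.} Let $D$ meet no segment. Cover the $i$th segment by $m$ stacked rectangles of height $r/m$ and width $20Vr/m$, centered on the segment. For large $m$ they lie in $D_i$ and miss $D$. Lemma \ref{slice} applies to each with no error term, and gives $J\ge rK(w_i)/m$. By independence and Lemma \ref{plane},
$$\PP\big(B_N\setminus E_\delta(D,\ell_\rho)\big)\le\exp\Big(-Nr\sum_iK(w_i)-cN+o(N)\Big).$$
So under the conditional law, all planes are carried away from the segments. Lemma \ref{barrier} now gives (a). It also gives the claim about $w_i$, which is carried near its segment.

\emph{Step 3.} Drop the index $i$, and let the segment lie on $x=vt$. Take $\rho\notin(\alpha,\beta)$, so that $F(\rho)\le j$. Let $k(y)$ be a function which equals $\rho$ for $|y|\ge2\eps$ and is bounded uniformly in $\eps$. Set
$$\psi(x,t)=\ell_\rho(x,t)+\int_0^{x-vt}(\rho-k(y))\,dy .$$
Then $|\psi-\ell_\rho|\le C\eps$, the density of $\psi$ is $k$, and $\psi_t-f(k)=F(\rho)-F(k)$. It suffices to find a lower and an upper barrier of this form.

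For the lower barrier, take $k=\beta$ on $(-\eps,0)$ and $k=\alpha$ on $(0,\eps)$, and interpolate linearly to $\rho$. Concavity gives $F(k)\ge F(\rho)$, so case (i) of Lemma \ref{barrier} applies off the segment. Near the segment, $\psi-w$ is a constant minus $(j-F(\rho))t$, so case (ii) applies.

For the upper barrier, take $k=k_0$ on $(-\eps,\eps)$ and interpolate linearly to $\rho$. If $\rho\le\alpha$, let $k_0=0$. If $\rho\ge\beta$, let $k_0=1$ for ASEP, and let $k_0$ be large for $q$--TAZRP. Then $F(k)\le F(\rho)$, so case (i) applies off the segment. The empty configuration and the full ASEP configuration never move, so their planes are carried by any clocks. In these cases (ii) applies near the segment. In the remaining case $v>0$, so $\psi_t=F(\rho)+vk_0\ge2\kappa$ near the segment, and (iii) applies.
\end{proof}

\subsubsection{The lower bound in the general case}
The idea is that only the entropy production on curves matters. For the Burgers equation, concentration on curves was proved by a different method in \cite{M}; we do not use that result.

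Let $I(\bh)<\infty$, and fix $M$ and $\eps>0$. Put $M'=M+4VT+1$, and let $\sigma$ be the finite measure $\sum_k|\mu_k|$ on $[-M',M']\times(0,T)$. Consider the compact family of $3V$--Lipschitz graphs $\gamma:[0,T]\to[-M',M']$. Choosing graphs greedily, we find a finite union $\Gamma$ of them such that $\sigma(\gamma\setminus\Gamma)<\eps$ for every $\gamma$. By compactness there is $r_0>0$ such that the $r_0$--neighborhood $U$ of any $\gamma$ satisfies
\begin{equation}\label{tube}
\sigma(U\setminus\Gamma)<\eps .
\end{equation}

Fix $\delta>0$ and use cells of size $r$. Call a row good if it lies in $\R\times[0,T]$ and starts at an $r$--good time. By Proposition \ref{blow} and averaging over $t_0$, we can arrange that the remaining rows have total height $o(1)$ as $r\to0$.

In a good row, consider each point $z$ of $\Gamma$ on the bottom edge and the solutions $w_k$ from \eqref{good}. If one of them is an antishock, select it. By Lemma \ref{order} it is unique up to a constant. Condition on the event $B_N$ of Proposition \ref{anti} for the selected antishocks, and do this in every good row. The rows are independent and the sets $D_z^\circ$ are disjoint. If $\Gamma$ consists of $p$ graphs, the conditioning event therefore has probability at least
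$$\exp\big(-N(I(\bh)+p\delta T)-o(N)\big).$$

Under the conditional law, we bound $e(C)$ in \eqref{chain} for $\phi=|h_k^N-h_k|$ and the widened cells $C^{(3)}$. We omit terms which vanish as $N\to\infty$.
\begin{itemize}
\item Suppose the row is good and $C^{(3)}\subset D_z$ for some $z$. By Lemma \ref{order} and Proposition \ref{anti}, \emph{every} $w_k$ is transported in $C^{(3)}$. So $e(C)\le2\delta r$.
\item For any other cell in a good row, $C^{(3)}$ meets neither $\Gamma$ nor a selected segment. Hopf--Lax solutions are transported there. Lemma \ref{stab}(b) gives $e(C)\le r\chi(\sigma_C/r)$, where $\sigma_C$ is the $\sigma$--measure of the interior of $C^{(3)}$.
\item In the remaining rows there is no conditioning, and $e(C)\le r\sup\chi$.
\end{itemize}
For small $r$, the widened cells of a $3$--chain lie in one neighborhood $U$ as in \eqref{tube}. By concavity of $\chi$, the total error along the chain is at most $2\delta T+T\chi(\eps/T)+o(1)$. With conditional probability tending to $1$, this bounds $\|\bh^N-\bh\|_M$. Choosing $\eps$, then $\delta$, then $r$ small completes the proof of Theorem \ref{main}.

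\subsubsection{Proof of Theorem \ref{full}}
In ASEP the heights are $1$--Lipschitz in space. By \eqref{lip}, outside an event of superexponentially small probability, $\bh^N$ lies in any given neighborhood of the compact set of admissible trajectories which are $2\kappa$--Lipschitz in time. Theorem \ref{main} shows that $I$ is lower semicontinuous on this set. A finite covering then turns the local bounds into the large deviation principle, which proves (a).

In (b), the heights are also $1$--Lipschitz in $c$. So closeness on a compact range of $c$ follows from closeness at finitely many values, and the same argument applies.

\section{A second class particle in ASEP}\label{s4}
\subsection{Statement of the theorem}
Let $0<q<1$ and $\lambda=\log(1/q)$. Start a second class particle $Q$ at the origin. Let $\eta$ be the configuration of first class particles, so that $\eta(0)=0$. Suppose that its height function $H$, after rescaling, converges locally uniformly to $h^0$. By projection, this describes any particle which is alone in its species.

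Fix $x\in\R$ and $t>0$, and put $g_*(y)=\Phi(x-y,t)$. Let $\mathcal G$ be the compact convex set of functions $g$ with $0\le g'\le1$ and $(y-x)^+\le g(y)\le g_*(y)$. Define
\begin{gather*}
R(g)=\int\big[S(g')-S(g_*')\big]dy,\qquad\Delta(g)=\min_{y\le0}(h^0+g)-\min_{y\in\R}(h^0+g),\\
\Lambda(v)=\sup_{\theta\ge0}\big[\theta v-(e^\theta-1)-q(e^{-\theta}-1)\big].
\end{gather*}
The function $\Lambda$ is the upper tail rate of a free particle, and it vanishes for $v\le1-q$.

\begin{theorem}\label{second}
Suppose that the initial density is not identically $1$ on any interval of negative numbers. Then
$$\lim_{N\to\infty}-\frac1N\log\PP(Q(Nt)>Nx)=t\Lambda(x/t)+\min_{g\in\mathcal G}\big\{R(g)+\lambda\Delta(g)\big\}.$$
\end{theorem}
The lower tail follows by exchanging particles with holes and reflecting space.

\begin{corollary}\label{flat}
Let $h^0(y)=-\rho y$ with $0<\rho<1$. Let $v\ge f'(\rho)$ and $j_0=f(\rho)-v\rho$. With $K(v,j)$ the integral in \eqref{K},
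$$\lim_{N\to\infty}-\frac1N\log\PP(Q(N)>Nv)=\Lambda(v)+\min_{j\ge j_0}\big\{K(v,j)+\lambda(j-j_0)\big\}.$$
The minimum is attained at $j=j_0$ if and only if
$$v\le v_c=(1-q)\Big(1-\rho-\frac{q\rho}{1-\rho+q\rho}\Big).$$
\end{corollary}
Below $v_c$, the rate depends on $q$ only through a change of time. For $v_c<v<1-q$, the optimal antishock satisfies $\beta(1-\alpha)=q^{-1}\alpha(1-\beta)$. The same relation characterizes the product shock measures of \cite{BeS}.

\subsection{Proof of Theorem \ref{second}}
\subsubsection{Duality}
The function $W_m$ below is a product duality function of the type in \cite{BC,CFG}. A formula for the law of $Q$ in terms of soft maxima was obtained in \cite{BD}. We prove the version that we need.

Let $\xi$ be an ASEP with left jumps of rate $1$ and right jumps of rate $q$, which initially occupies the sites $y>X$. Let $Z(y)$ be the number of its particles at sites at most $y$. Put $\phi=H+Z$, so that $\phi(y)-\phi(y-1)=\xi(y)-\eta(y)$. Call $y$ an up step or a down step if this difference is $1$ or $-1$. Its level is $l(y)=\min(\phi(y-1),\phi(y))$. For $m\in\Z$, define
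$$W_m(H,\xi)=(q^{\phi(y_0)-m};q)_\infty\prod_{\text{up steps }y\le y_0}(1-q^{l(y)-m})\prod_{\text{down steps }y>y_0}(1-q^{l(y)-m}).$$
The two products are finite, and moving $y_0$ by one does not change the value. Taking $y_0$ to minimize $\phi$ shows that $W_m\in[0,1]$, and that $W_m=0$ for $m\ge\min\phi$.

\begin{lemma}\label{dual}
Form $\phi$ from $H$ at time $0$ and $\xi$ at time $\tau$, and take $y_0=0$. Let $b=\min\phi$. Let $a$ be the least level of an up step $y\le0$, or $\infty$ if there is none. Let $L$ be one more than the number of factors in the two products. Then, with constants depending only on $q$,
$$c\,\EE[q^{a-b}/L]\le\PP(Q(\tau)>X)\le C\,\EE[Lq^{a-b}].$$
\end{lemma}
\begin{proof}
We first check that the generators of $H$ and $\xi$ act equally on $W_m$. Take $y_0$ far to the left and consider the bond $(y,y+1)$.
\begin{itemize}
\item If $\eta$ or $\xi$ is constant on the bond, a jump only moves a step horizontally, and $W_m$ is unchanged.
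\item If they are nonconstant and opposite, the two possible jumps have the same rate and the same effect on $\phi$.
\item If they are nonconstant and equal, then $\phi$ is flat there, with some value $k$. One jump has rate $1$ and multiplies $W_m$ by $1-q^{k-m}$. The other has rate $q$ and multiplies it by $1-q^{k-1-m}$. Each contributes $-q^{k-m}W_m$.
\end{itemize}
For fixed $\xi$, $W_m$ is a bounded local function of $H$, and the size of its support grows at most like a Poisson process. So we may differentiate $\EE W_m(H_s,\xi_{\tau-s})$ in $s$, and we obtain
$$\EE(q^{H(X,\tau)-m};q)_\infty=\EE W_m(H,\xi_\tau).$$

Let $H^+(y)=H(y)+1_{\{Q>y\}}$ be the height function which includes $Q$. Subtract the identities for $H^+$ and $H$, and sum over $m$. The left side telescopes, so
$$\PP(Q(\tau)>X)=\EE\sum_m\big[W_m(H^+,\xi_\tau)-W_m(H,\xi_\tau)\big].$$
With $y_0=0$, passing from $H$ to $H^+$ raises the level of each up step $y<0$ by one and removes any up step at $0$. No other factor changes, so all terms are nonnegative. They vanish for $m>b$ and are at most $Lq^{a-m}$ for $m\le b$. This gives the upper bound.

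For the lower bound, take the largest $m$ with $q^{b-m}(L+(1-q)^{-1})\le1/2$. Then $W_m(H,\xi_\tau)\ge1/2$, so this term is at least $(1-q)q^{a-m}/2\ge cq^{a-b}/L$.
\end{proof}

\subsubsection{The step initial condition}
Take $X=\lfloor Nx\rfloor$ and $\tau=Nt$. For TASEP, the rate function in the next lemma appears in \cite{QT}.

\begin{lemma}\label{step}
At time $Nt$, the rescaled function $Z$ satisfies the large deviation principle with rate $R$ on $\mathcal G$, and $\infty$ elsewhere.
\end{lemma}
\begin{proof}
In the variable $x-y$, $Z$ is the height function of ASEP with step initial condition. By Theorem \ref{full}, we must minimize $I(h)$ over weak solutions which start from the step and end at $g$. Such an $h$ lies between the step and the fan $\Phi$, by \eqref{cone} and $h_t\ge0$. So $g\in\mathcal G$.

Let $A(s)$ be the integral at time $s$ of $S(\rho)$ minus its value for the fan. The fan produces no entropy, and $h$ agrees with it outside a bounded interval. So $\mu(\R\times(s,s'))=A(s')-A(s)$ for almost all $s<s'$. Also $A(0+)=0$, and $\liminf_{s\to t}A(s)\ge R(g)$ by convexity. Hence $I(h)\ge R(g)$.

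Conversely, let $h$ be the reflection of the Hopf--Lax solution started from the reflection of $g$. This construction sends the step to the constant step, and it sends $g_*$ to the fan. By monotonicity, $h$ starts from the step. The entropy inequality gives $\mu\ge0$ and $A(s)\le R(g)$, so $I(h)\le R(g)$.
\end{proof}

\subsubsection{The general case}
The variable $L$ is at most $|X|+1$ plus twice a Poisson variable of mean $Nt$, so it does not affect exponential rates. We have $Z(y)\ge(y-X)^+$, and $H$ has slopes in $[-1,0]$. So if the rescaled $Z$ is close to $g\in\mathcal G$ on a large interval, then $b/N$ is close to $\min(h^0+g)$. Likewise $N^{-1}\min_{y\le0}\phi$ is close to $\min_{y\le0}(h^0+g)$. Note that $a\ge\min_{y\le0}\phi$.

We also need to create up steps. Suppose that at time $N(t-\delta)$, $\xi$ has a particle within distance $A\delta N$ of a given site. Then that site is occupied at time $Nt$ with conditional probability at least $e^{-C_A\delta N}$. To see this, divide the remaining time into $\lceil A\delta N\rceil$ equal intervals. In each one, require that the clock from the current site toward the target rings once, and that no other clock out of these two sites rings. After arrival, require that no clock out of the target rings. By \eqref{lip}, the rescaled $Z$ changes by $O(\delta)$ during this time.

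\emph{Suppose that $x<(1-q)t$.} The upper bound on the probability follows from Lemmas \ref{dual} and \ref{step}, by covering $\mathcal G$ with small balls.

For the lower bound, fix $g\in\mathcal G$. Since $R$ is convex and $\Delta$ is continuous, we may replace $g$ by $(1-\eps)g+\eps g_*$. Then $g'$ is locally bounded away from $0$ to the right of $y_-=x-(1-q)t<0$. The minimum of $h^0+g$ over $y\le0$ is attained in $[y_-,0]$. Choose $y_1\in(y_-,0)$ where it is nearly attained. By assumption, $\eta$ has holes $y_N$ with $y_N/N\to y_1$.

Apply Theorem \ref{main} to the optimal trajectory from Lemma \ref{step}. With probability at least $e^{-NR(g)-o(N)}$, the rescaled $Z$ is within $O(\delta)$ of $g$ at time $N(t-\delta)$. There is then a particle within $O(\delta N)$ of $y_N$, and we move it to $y_N$ as above. This creates an up step, so $a\le\phi(y_N)$. Lemma \ref{dual} gives the lower bound as $\delta\to0$.

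\emph{Suppose that $x\ge(1-q)t$.} Every $g\in\mathcal G$ vanishes for $y\le0$. Hence $\Delta(g)\ge\Delta(g_*)$, and the minimum in the theorem is $\lambda\Delta(g_*)$. If $\eta$ is empty, then $Q$ is a free particle and $q^{a-b}=1_{\{Z(0)\ge1\}}$. In that case Lemma \ref{dual} and Cram\'er's theorem give
\begin{equation}\label{lead}
\PP(Z(0)\ge1)=e^{-Nt\Lambda(x/t)+o(N)} .
\end{equation}
For general $\eta$, $a<\infty$ requires $Z(0)\ge1$. By Lemma \ref{step}, $a-b\ge N(\Delta(g_*)-\eps)$ outside an event of superexponentially small probability. This proves the upper bound.

For the lower bound, consider two events at time $N(t-\delta)$. The first is $Z(0)\ge1$. The second is that the rescaled $Z$ is at least $g_*-C\delta$ on a large interval, and its probability tends to $1$. Both events are increasing. The process $Z$ is monotone, starts deterministically, and jumps only between comparable states. So the events are positively correlated, by Harris' theorem \cite{H} and approximation by finite intervals.

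By \eqref{lead} at the shifted point, $Z(-\lceil\delta N\rceil)\ge1$ is exponentially less likely than $Z(0)\ge1$. We may therefore assume that a particle lies within $\lceil\delta N\rceil$ of $0$, and we move it to $0$. Since $\eta(0)=0$, this gives $a\le\phi(0)$ and $a-b\le N(\Delta(g_*)+O(\delta))$. Letting $\delta\to0$ completes the proof.

\subsubsection{Proof of Corollary \ref{flat}}
Take $t=1$ and $x=v$. Among $g\in\mathcal G$ with a given value $g(y)$, the functional $R$ is minimized by the taut string. This function follows the two tangents from $(y,g(y))$ to the graph of $g_*$, and it equals $g_*$ elsewhere. It is the final value of a solution with a single antishock, so its cost is $K(v-y,g(y))$.

Given $g$, let $y\le0$ minimize $g(y)-\rho y$ over $y\le0$, and call the minimum $j$. Since $\min(h^0+g)\le j_0$, we have $\Delta(g)\ge(j-j_0)^+$. For $k\le\rho$ we have $f(k)-(v-y)k-g(y)\ge F(k)-j$, and for $k\ge\rho$ we have $F(k)\le j_0$. Hence $R(g)\ge K(v,\max(j,j_0))$, which proves one inequality.

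For the other, note that $K(v,j)=\infty$ for $j<(-v)^+$ and $K(v,j)=0$ for $j\ge f^*(v)$. So let $j\ge j_0$ lie between these two values, and take the taut string with $g(0)=j$. Its two tangents have slopes at most $\rho$. Therefore $\min(h^0+g)=j_0$ and $\Delta(g)\le j-j_0$, while $R(g)=K(v,j)$.

Finally, $K$ is convex in $j$, and $\partial_jK=-\log\frac{\beta(1-\alpha)}{\alpha(1-\beta)}$, where $\alpha\le\beta$ are the roots of $F=j$. At $j=j_0$ the roots are $\beta=\rho$ and $\alpha=1-\rho-v/(1-q)$. So $j_0$ is optimal exactly when $\alpha\ge q\rho/(1-\rho+q\rho)$, that is, when $v\le v_c$.

\begin{thebibliography}{99}\small
\bibitem{ACG} A. Aggarwal, I. Corwin, P. Ghosal, The ASEP speed process, arXiv:2204.05395.
\bibitem{ACH} A. Aggarwal, I. Corwin, M. Hegde, Scaling limit of the colored ASEP and stochastic six-vertex models, arXiv:2403.01341.
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford, 2000.
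\bibitem{BS} G. Barles, P. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, Asymptotic Anal. 4 (1991).
\bibitem{BeS} V. Belitsky, G. Sch\"utz, Diffusion and scattering of shocks in the partially asymmetric simple exclusion process, Electron. J. Probab. 7 (2002).
\bibitem{BBMN} G. Bellettini, L. Bertini, M. Mariani, M. Novaga, $\Gamma$-entropy cost for scalar conservation laws, arXiv:0712.1198.
\bibitem{BC} A. Borodin, I. Corwin, Dynamic ASEP, duality, and continuous $q^{-1}$-Hermite polynomials, IMRN (2020).
\bibitem{BW} A. Borodin, M. Wheeler, Colored stochastic vertex models and their spectral theory, Ast\'erisque 437 (2022).
\bibitem{BD} A. Bufetov, A. Dordzhiev, Second-class particle in ASEP. Rarefaction fan, arXiv:2611.23191.
\bibitem{CFG} G. Carinci, C. Franceschini, W. Groenevelt, $q$-Orthogonal dualities for asymmetric particle systems, Electron. J. Probab. 26 (2021).
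\bibitem{CL} M. Crandall, P.-L. Lions, Viscosity solutions of Hamilton--Jacobi equations, Trans. AMS 277 (1983).
\bibitem{Da} C. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, Springer, 2016.
\bibitem{DDV} S. Das, D. Dauvergne, B. Vir\'ag, Upper tail large deviations of the directed landscape, preprint, 2024.
\bibitem{DZ} S. Das, W. Zhu, Upper-tail large deviation principle for the ASEP, arXiv:2104.00661.
\bibitem{DOW} C. De Lellis, F. Otto, M. Westdickenberg, Minimal entropy conditions for Burgers equation, Quart. Appl. Math. 62 (2004).
\bibitem{H} T. Harris, A correlation inequality for Markov processes in partially ordered state spaces, Ann. Probab. 5 (1977).
\bibitem{IM} C. Imbert, R. Monneau, Flux-limited solutions for quasi-convex Hamilton--Jacobi equations on networks, Ann. Sci. \'ENS 50 (2017).
\bibitem{J} L. Jensen, Large deviations of the asymmetric simple exclusion process in one dimension, thesis, New York University, 2000.
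\bibitem{K} J. Kuan, Probability distributions of multi-species $q$-TAZRP and ASEP as double cosets of parabolic subgroups, arXiv:1801.02313.
\bibitem{L} T. Liggett, Coupling the simple exclusion process, Ann. Probab. 4 (1976).
\bibitem{M} E. Marconi, The rectifiability of the entropy defect measure for Burgers equation, arXiv:2004.09932.
\bibitem{QT} J. Quastel, L.-C. Tsai, Hydrodynamic large deviations of TASEP, arXiv:2104.04444.
\bibitem{Re} F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\Z^d$, Comm. Math. Phys. 140 (1991).
\bibitem{SW} T. Sasamoto, M. Wadati, Exact results for one-dimensional totally asymmetric diffusion models, J. Phys. A 31 (1998).
\bibitem{Sp} F. Spitzer, Interaction of Markov processes, Adv. Math. 5 (1970).
\bibitem{T} Y. Takeyama, Algebraic construction of multi-species $q$-Boson system, preprint, 2015.
\bibitem{TW2} C. Tracy, H. Widom, On the distribution of a second-class particle in the asymmetric simple exclusion process, J. Phys. A 42 (2009).
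\bibitem{TW3} C. Tracy, H. Widom, On the asymmetric simple exclusion process with multiple species, J. Stat. Phys. 150 (2013).
\bibitem{V} S. R. S. Varadhan, Large deviations for the asymmetric simple exclusion process, Adv. Stud. Pure Math. 39 (2004).
\bibitem{Va} A. Vasseur, Strong traces for solutions of multidimensional scalar conservation laws, Arch. Ration. Mech. Anal. 160 (2001).
\end{thebibliography}
\end{document}
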